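\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Blow-ups of the complex full Kostant-Toda lattice]{Blow-ups of the Complex Full Kostant-Toda Lattice: A Sharp Bound for the Oscillation of Wronskians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The blow-ups of the finite non-periodic Toda lattice are the zeros of its $\tau$-functions. Kodama and Ye, and later Casian and Kodama, counted them for real tridiagonal matrices. This paper treats the complex full Kostant-Toda lattice. The main theorem concerns the Wronskian of any $k$ independent \emph{complex} solutions of a real disconjugate equation of order $n$: its number of real zeros, plus $1/\pi$ times the total variation of its argument, is at most $k(n-k)$. The bound is sharp. For real solutions the second term vanishes, and one obtains the inequality in the Grassmann convexity conjecture. For a Toda flow with real spectrum, the theorem determines the number of zeros of $\tau_k$ in every horizontal strip with the sharp error $k(n-k)$, in place of the classical $\binom nk-1$. For arbitrary complex spectrum, it bounds the number of zeros in a disc by a polynomial in $n$ and $k$.
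\end{abstract}

\maketitle
\tableofcontents

\section{Outline of the paper}

Section \ref{s:setup} writes the $\tau$-functions of the full Kostant-Toda lattice as Wronskians and states the main result, Theorem \ref{main}. The starting point is the survey of Kodama and Shipman \cite{KS}, whose last section counts the blow-ups of the real tridiagonal lattice following \cite{KY,CK}. A complex solution typically has no blow-up in real time, so we measure the turning of the argument of each $\tau$-function together with its zeros. The section also compares the theorem with the earlier bounds of \cite{ShSh,SSS1,SSS2,Vo}.

Section \ref{s:real} contains two facts about real zeros that serve as tools. A real Wronskian has at most $k(n-k)$ zeros, and a complex Wronskian with that many real zeros comes from a real subspace. These are the Grassmann convexity and total reality conjectures \cite{ShSh,SeSh}. We know of no published proof to cite and therefore include one, but we claim no priority for these two statements. The results quoted there are from \cite{Lu,BFZ,So1}.

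Section \ref{s:complex} proves Theorem \ref{main}. A maximum principle on the complex Grassmannian shows that the largest oscillation is attained by a Wronskian with $k(n-k)$ real zeros.

Section \ref{s:toda} applies the theorem to the Toda lattice. For real spectrum we obtain a sharp inequality in real time, a refinement that depends on the limits of the flow as $t\to\pm\infty$, and a sharp count of the blow-ups in complex time. We then allow arbitrary complex spectrum.

Section \ref{s:other} gives the corresponding sharp bounds for the Lie algebras of types $B$, $C$ and $G_2$, and consequences for KP solitons and sparse polynomials. Types $D$, $E$ and $F$ are not treated.

\section{The full Kostant-Toda lattice and disconjugate equations}\label{s:setup}

\subsection{The $\tau$-functions as Wronskians}\label{ss:tau}

Let $X$ be a complex $n\times n$ matrix in Hessenberg form, with 1's on the superdiagonal and 0's above it. The full Kostant-Toda lattice \cite{EFS,KS} is the equation
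\begin{equation}\label{toda}
\frac{dX}{dt}=[X,\Pi_{\mathcal N_-}X],
\end{equation}
where $\Pi_{\mathcal N_-}$ takes the strictly lower triangular part. If $e^{tX(0)}=u(t)b(t)$ with $u$ lower unipotent and $b$ upper triangular, then $X(t)=u^{-1}X(0)u$. The leading principal $k\times k$ minor $\tau_k(t)$ of $e^{tX(0)}$ satisfies
\begin{equation}\label{logder}
\frac{\tau_k'}{\tau_k}=X_{11}+\cdots+X_{kk}.
\end{equation}
Thus $X(t)$ blows up exactly at the zeros of $\tau_1,\dots,\tau_{n-1}$. We always count zeros with multiplicity. Xie \cite{Xie} describes the local form of the blow-ups; our concern is their number.

Let $(y_1,\dots,y_n)$ be the first row of $e^{tX(0)}$, and let $\chi$ be the characteristic polynomial of $X(0)$. The Hessenberg form gives
\[
\bigl(y_j^{(i-1)}(t)\bigr)_{1\le i,j\le n}=Le^{tX(0)}
\]
with $L$ constant and lower unipotent. Hence the $y_j$ form a basis of the solutions of $\chi(\partial)y=0$, where $\partial=d/dt$, and
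\begin{equation}\label{tauwr}
\tau_k=\Wr(y_1,\dots,y_k).
\end{equation}
Conversely, a basis whose Wronskian matrix at $0$ is a lower unipotent $L$ arises from $X(0)=L^{-1}C_\chi L$, where $C_\chi$ is the companion matrix. So, up to a constant, $\tau_k$ can be the Wronskian of any $k$ solutions, provided that this Wronskian is nonzero at $t=0$.

\subsection{The oscillation index}

An $n$-dimensional space $E$ of real smooth functions on an interval $I$ is \emph{disconjugate} if every nonzero member has at most $n-1$ zeros in $I$. These are the solution spaces of disconjugate equations of order $n$ with smooth coefficients \cite{Co}. By Rolle's theorem, the kernel of a product of real operators $\partial-a_j(t)$ is disconjugate. This applies to $\chi(\partial)$ on $\R$ whenever the spectrum of $X(0)$ is real, even if $X(0)$ is not.

Fix $1\le k\le n-1$, and let $Gr(k,E_\C)$ be the Grassmannian of $k$-dimensional subspaces of $E_\C=E\otimes\C$. Its dimension is
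\[
d=k(n-k).
\]
For $V\in Gr(k,E_\C)$, let $W_V$ be the Wronskian of a basis of $V$. It is defined up to a nonzero constant and is linear in the Pl\"ucker coordinates. We call $V$ \emph{real} if it has a basis in $E$.

\begin{Definition}
Let $f$ be a smooth complex function on an interval $K$ whose zeros have finite order, and let $Z_K(f)$ be their number. The \emph{index} of $f$ is
\[
\ind_K(f)=Z_K(f)+\frac1\pi\int_K\Bigl|\im\frac{f'(t)}{f(t)}\Bigr|\,dt .
\]
\end{Definition}

Up to normalization this is the index of Voorhoeve \cite{Vo}; see also \cite{KhY}. The integral is the total variation of $\arg f$ away from the zeros. For every $z\in\C$ we have
\begin{equation}\label{subadd}
\ind_K(fg)\le\ind_K(f)+\ind_K(g),\qquad \ind_K(t-z)\le1 .
\end{equation}

\begin{Example}
For $n=2$ and eigenvalues $0,1$, we have $\tau_1=1+ce^t$ up to a constant. If $c\neq0$, its index on $\R$ is $|\arg c|/\pi$, where $-\pi<\arg c\le\pi$. For real $c$ this is $0$ or $1$, according as the flow is regular or blows up. These are the two kinds of edges of the moment polytope in \cite{CK}, and the index interpolates between them.
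\end{Example}

\begin{Theorem}\label{main}
Let $E$ be an $n$-dimensional disconjugate space on $I$. For every $V\in Gr(k,E_\C)$,
\begin{equation}\label{maineq}
Z_I(W_V)+\frac1\pi\int_I\Bigl|\im\frac{W_V'(t)}{W_V(t)}\Bigr|\,dt\ \le\ k(n-k).
\end{equation}
For every $E$ and $k$, equality holds for some $V$.
\end{Theorem}

The case $k=1$ follows from Voorhoeve's complex Rolle theorem \cite{Vo}. For real $V$, the theorem is the smooth form of the conjecture of B.~Shapiro and M.~Shapiro, who prove it for $(k,n)=(2,4)$ in \cite{ShSh}. Saldanha, Shapiro and Shapiro prove the real statement for $k=2$ and $k=n-2$, and show that $k(n-k)$ simple zeros can always occur \cite{SSS1}. For $k>2$ they obtain the upper bound $2^{3-k}(n-k+1)^{2k-3}$ in \cite{SSS2}. These works do not consider complex subspaces, and the complex case cannot be reduced to the real one by taking real parts.

\begin{Example}
Let $E$ be spanned by $1,e^t,e^{2t},e^{4t}$, and let $k=2$. The Wronskians of pairs in $E$ span the functions $e^t,e^{2t},\dots,e^{6t}$. Every real bivector in dimension four is a sum of two decomposable ones. So every real combination of these six exponentials has the form
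\[
\Wr(f_1,f_2)+\Wr(f_3,f_4)=\mathrm{Re}\,\Wr(f_1+if_3,\,f_2-if_4),\qquad f_j\in E .
\]
Thus $\mathrm{Re}\,W_V$ can have five real zeros, although $k(n-k)=4$.
\end{Example}

\subsection{Zeros and Schubert cells}

For $t\in I$, let $F^p(t)\subset E_\C$ consist of the functions that vanish to order at least $p$ at $t$. These subspaces form a complete real flag, with $F^p(t)$ of codimension $p$. A subspace $V$ has a basis whose orders of vanishing at $t$ are $\nu_1<\cdots<\nu_k\le n-1$. The leading Taylor coefficient of its Wronskian is a nonzero multiple of the Vandermonde determinant of the $\nu_i$, and
\begin{equation}\label{order}
\mathrm{ord}_t\,W_V=\sum_{i=1}^k(\nu_i-i+1).
\end{equation}
The subspaces with the same $\nu_i$ form a Schubert cell $\Omega(V,t)$. It is the orbit of $V$ under the stabilizer of the flag, and its codimension is the number (\ref{order}). Each $\nu_i$ is upper semicontinuous in $V$.

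For $V=F^{n-k}(t_0)$ the order at $t_0$ is $k(n-k)$. The last assertion of Theorem \ref{main} therefore follows from (\ref{maineq}).

\section{Total positivity and real zeros}\label{s:real}

In this section $I$ is open.

\subsection{The flags of a disconjugate space}

Let $U$ be the group of real upper unipotent matrices and $B_-$ the group of real invertible lower triangular matrices. A \emph{flag minor} of order $p$ uses the first $p$ rows and any $p$ columns. The \emph{corner minor} is the flag minor that uses the last $p$ columns.

Left multiplication by $B_-$ rescales all flag minors of a given order by a common nonzero factor, and right multiplication by $B_-$ rescales each corner minor. The corner minors of $g$ are all nonzero exactly when $g\in B_-w_0B_-$, where $w_0$ is the antidiagonal permutation matrix.

Let $U_{\ge0}$ be the closed semigroup of matrices in $U$ with nonnegative minors. Let $U_{>0}$ consist of those elements of $U_{\ge 0}$ whose corner minors are nonzero. We use the following standard fact \cite{Lu,BFZ}: \emph{every minor that is not identically zero on $U$ is positive on $U_{>0}$}. In particular, $U_{>0}$ is open in $U$, and all flag minors are positive on it.

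The next lemma is a matrix form of P\'olya's factorization; compare \cite{Co,SSS1}.

\begin{Lemma}\label{polya}
Let $t_1<\cdots<t_{r+1}$ lie in $I$. There are coordinates $E\cong\R^n$ and matrices $x_1,\dots,x_{r+1}\in U$ such that $x_{j+1}x_j^{-1}\in U_{>0}$, and such that $v\in F^p(t_j)$ if and only if the first $p$ entries of $x_jv$ vanish.
\end{Lemma}

\begin{proof}
Take $c>t_{r+1}$ in $I$ and a basis $y_1,\dots,y_n$ of $E$ in which $y_j$ vanishes to order $n-j$ at $c$. Let $Y(t)=(y_j^{(i-1)}(t))$. For $t<c$ the leading principal minors of $Y$ are nonzero. Indeed, if the $j$th one vanished, a combination of $y_1,\dots,y_j$ would have $j$ zeros at $t$ and $n-j$ zeros at $c$. Hence $Y=bx$ with $b(t)\in B_-$ and $x(t)\in U$. After changing the signs of the $y_j$, we may assume that $b$ has a positive diagonal. Put $x_j=x(t_j)$; the description of $F^p(t_j)$ is then clear.

The matrix $C=Y'Y^{-1}$ has companion form, and $x'x^{-1}=b^{-1}Cb-b^{-1}b'$. The left side is strictly upper triangular. The right side vanishes above the superdiagonal and has superdiagonal entries $b_{i+1,i+1}/b_{ii}>0$. So $x_{j+1}x_j^{-1}$ is a limit of products of elementary matrices $1+aE_{i,i+1}$ with $a\ge0$, and it lies in $U_{\ge0}$.

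Its corner minor of order $p$ is a nonzero multiple of that of $Y(t_{j+1})Y(t_j)^{-1}$. The latter is the Wronskian of $F^{n-p}(t_j)$ at $t_{j+1}$, which is nonzero by disconjugacy.
\end{proof}

\subsection{Transversality}

We turn a linear relation among conormal vectors into a deformation of the sequence $x_1,\dots,x_{r+1}$. The deformation is analogous to the bending of a polygon. Arguments showing that positivity is both open and closed in a family are familiar from the theory of positive configurations of flags \cite{FG,FTWZ}.

\begin{Proposition}\label{bend}
Let $x_1,\dots,x_{r+1}\in U$ satisfy $x_{j+1}x_j^{-1}\in U_{>0}$. Let $N_1,\dots,N_r$ be real matrices such that each $M_j=x_jN_jx_j^{-1}$ is strictly lower triangular, and
\[
N_iN_j=0\quad\text{for all }i,j,\qquad N_1+\cdots+N_r=0 .
\]
Then all $N_j$ are zero.
\end{Proposition}

\begin{proof}
For $s\in\R$ put $z_j(s)=x_j\bigl(1+s(N_1+\cdots+N_{j-1})\bigr)$. These matrices are invertible, $z_1=x_1$, $z_{r+1}=x_{r+1}$, and
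\begin{equation}\label{zz}
z_{j+1}z_j^{-1}=x_{j+1}x_j^{-1}(1+sM_j).
\end{equation}
Hence $z_{j+1}z_j^{-1}$ has nonzero corner minors for every $s$.

Let $S$ be the set of $s$ for which each $z_j$ factors as $b_j\tilde x_j$, with $b_j\in B_-$ and $\tilde x_j\in U$, and each $h_j=\tilde x_{j+1}\tilde x_j^{-1}$ lies in $U_{>0}$. This set is open and contains $0$.

It is also closed. For $s\in S$ we have $h_r\cdots h_1=x_{r+1}x_1^{-1}$. The factors have nonnegative entries and unit diagonal, so each is bounded entrywise by this fixed product. Along a convergent sequence in $S$ we may therefore assume that the $h_j$ converge in $U_{\ge0}$. Then $\tilde x_j=h_{j-1}\cdots h_1x_1$ converges, and $b_j=z_j\tilde x_j^{-1}$ converges in $B_-$. In the limit, $h_j=b_{j+1}^{-1}z_{j+1}z_j^{-1}b_j$ has nonzero corner minors and so lies in $U_{>0}$. Thus $S=\R$.

Suppose that $j$ is the least index with $N_j\ne0$. Then $z_j=x_j$ and $b_j=1$. Write $h=x_{j+1}x_j^{-1}$ and $M'=hM_jh^{-1}$. By (\ref{zz}),
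\[
(1+sM')h=b_{j+1}(s)h_j(s),
\]
so no flag minor of $(1+sM')h$ vanishes for any real $s$.

We show by induction on $p$ that $M'_{pq}=0$ for $q\ge p$. Let $\rho_1,\dots,\rho_n$ be the rows of $h$. If the claim holds for the first $p-1$ rows of $M'$, the flag minors of order $p$ are the coordinates of
\[
\rho_1\wedge\cdots\wedge\rho_{p-1}\wedge\Bigl(\rho_p+s\sum_qM'_{pq}\rho_q\Bigr).
\]
They are affine in $s$ and never zero, so they are constant. Hence $\sum_qM'_{pq}\rho_q$ lies in the span of $\rho_1,\dots,\rho_{p-1}$, which proves the claim.

Now $M_j$ and $M'$ are both strictly lower triangular. Write $h=bw_0b'$ with $b,b'\in B_-$. Then $b'M_jb'^{-1}=w_0^{-1}b^{-1}M'bw_0$ is both strictly lower and strictly upper triangular. So $M_j=0$, a contradiction.
\end{proof}

\begin{Corollary}\label{trans}
Let $V$ be real and let $t_1<\cdots<t_r$ lie in $I$. Then the cells $\Omega(V,t_j)$ meet transversally at $V$. In particular, $Z_I(W_V)\le d$.
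\end{Corollary}

\begin{proof}
By the trace form, the cotangent space of the real Grassmannian at $V$ is the space of real endomorphisms $N$ with image in $V$ and $NV=0$. The product of any two of these is zero. Since $\Omega(V,t_j)$ is an orbit of the stabilizer of the flag at $t_j$, its conormal space consists of those $N$ that also map each $F^p(t_j)$ into $F^{p+1}(t_j)$.

Choose $t_{r+1}>t_r$ in $I$ and apply Lemma \ref{polya}. The last condition says that $x_jNx_j^{-1}$ is strictly lower triangular. By Proposition \ref{bend}, the conormal spaces are linearly independent, and so are their complexifications. Their dimensions are the orders (\ref{order}), whose sum is therefore at most $d$.
\end{proof}

\subsection{Reality}

Let $\delta$ be the degree of $Gr(k,E_\C)$ in the Pl\"ucker embedding. Sottile \cite{So1} proves the following for the space of polynomials of degree less than $n$: \emph{there are distinct real $s_1,\dots,s_d$ such that the equations $W_V(s_i)=0$ have $\delta$ solutions $V$, all real and nondegenerate}. For this space, reality for all real $s_i$ is the theorem of Eremenko and Gabrielov ($k=2$) and of Mukhin, Tarasov and Varchenko \cite{EG,MTV}; see also \cite{KP}. The passage from transversality to reality used below is the continuity method of \cite{So2}. We need it for multiple zeros as well.

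\begin{Proposition}\label{reality}
If $V\in Gr(k,E_\C)$ and $Z_I(W_V)\ge d$, then $V$ is real.
\end{Proposition}

\begin{proof}
For $\mathbf t=(t_1\le\cdots\le t_d)$ in $I^d$, consider the divided differences
\begin{equation}\label{system}
W_V[t_1,\dots,t_i]=0,\qquad i=1,\dots,d .
\end{equation}
These equations are linear in the Pl\"ucker coordinates and continuous in $\mathbf t$. They say that $W_V$ vanishes at the $t_i$ with at least the listed multiplicities. We must show that all their solutions are real.

\emph{Step 1: a real solution $V$ is isolated among the complex solutions.} By Corollary \ref{trans}, $W_V$ has exactly the listed multiplicities. For a nearby solution, no $\nu_i$ can increase at a listed point, and the sum (\ref{order}) cannot decrease. So a nearby solution lies in all the cells $\Omega(V,t_i)$. Taken over the distinct listed points, these cells meet transversally at $V$, and their codimensions add up to $d$. Hence $V$ is isolated.

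If the $t_i$ are distinct, $V$ is also nondegenerate. Indeed, its orders at $t_i$ are $0,\dots,k-2,k$, so the $k\times k$ Wronskian matrix at $t_i$ has rank $k-1$. Its entries can be varied freely by varying the basis in $E_\C$. Thus $W_V(t_i)$ has a nonzero differential, which spans the conormal line of $\Omega(V,t_i)$.

\emph{Step 2: for distinct $t_i$ there are at least $\delta$ real solutions.} By Step 1, the implicit function theorem and the compactness of the real Grassmannian, the number of real solutions is locally constant on $\{t_1<\cdots<t_d\}$. This set is connected, so the number is constant.

Fix $t_0\in I$ and a basis $y_j=(t-t_0)^{j-1}+O((t-t_0)^n)$ of $E$. As $\varepsilon\to0$, the functions $\varepsilon^{1-j}y_j(t_0+\varepsilon s)$ converge to $s^{j-1}$ with all derivatives, locally uniformly in $s$. Sottile's $\delta$ nondegenerate real solutions therefore persist for $t_i=t_0+\varepsilon s_i$ when $\varepsilon$ is small.

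\emph{Step 3: there are no other solutions.} Let $\mathbf t$ be arbitrary, and suppose that $V_*$ is a solution that is not real. The real solutions are finite in number by Step 1. Let $m$ be the sum of their local multiplicities. They have a neighborhood $O$, not containing $V_*$, in which every linear system close to (\ref{system}) has exactly $m$ solutions, counted with multiplicity.

Take $\mathbf t'$ near $\mathbf t$ with distinct entries. By compactness its real solutions lie in $O$, so $m\ge\delta$ by Step 2. Next, perturb (\ref{system}) generically among the systems of $d$ linear forms that vanish at $V_*$. Since $V_*$ is the only common zero of all such forms, the perturbed system has finitely many solutions. By B\'ezout's theorem their total multiplicity is $\delta$. But they include $V_*$ as well as $m\ge\delta$ solutions in $O$, a contradiction.
\end{proof}

\section{The index on the complex Grassmannian}\label{s:complex}

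Here we prove (\ref{maineq}). It is enough to do so on each compact subinterval $K\subset I$ of positive length.

\subsection{A maximum principle}

Assume first that $E$ consists of real analytic functions and is disconjugate on an open interval containing $K$. Write $\Phi(V)=\ind_K(W_V)$.

\begin{Lemma}\label{usc}
The function $\Phi$ is upper semicontinuous on $Gr(k,E_\C)$.
\end{Lemma}

\begin{proof}
Let $m=Z_K(W_{V_0})$, and choose bases continuously for $V$ near $V_0$. Take a small complex neighborhood of $K$ in whose closure $W_{V_0}$ has only these $m$ zeros. By Hurwitz's theorem, for $V$ close to $V_0$ we have there
\[
W_V(t)=g_V(t)\prod_{a=1}^m\bigl(t-z_a(V)\bigr),
\]
where $g_V$ has no zeros and converges uniformly to $g_{V_0}$ as $V\to V_0$. By (\ref{subadd}), $\Phi(V)\le m+\ind_K(g_V)$. The right side tends to $m+\ind_K(g_{V_0})$. This equals $\Phi(V_0)$, because the $z_a(V_0)$ lie in $K$.
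\end{proof}

The Grassmannian is compact, so $\Phi$ has a maximum. It is not plurisubharmonic everywhere, but it is subharmonic along any curve on which the zeros in $K$ stay fixed. This gives the key step.

\begin{Proposition}\label{maxprinc}
The maximum of $\Phi$ is attained at a subspace $V_0$ with $Z_K(W_{V_0})\ge d$.
\end{Proposition}

\begin{proof}
Among the points where $\Phi$ is maximal, choose $V_0$ with $m=Z_K(W_{V_0})$ as large as possible. Suppose that $m<d$. Let $P(t)$ be the real monic polynomial whose roots are these $m$ zeros.

The condition that $P$ divides $W_V$ consists of $m$ linear equations in the Pl\"ucker coordinates. Every component of the variety that they define has dimension at least $d-m\ge1$. So this variety contains an irreducible projective curve through $V_0$. Let $\zeta\mapsto V(\zeta)$ be its normalization, defined on a compact connected Riemann surface $\Sigma$.

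Let $S\subset\Sigma$ be the set where $\Phi(V(\zeta))=\Phi(V_0)$. It is nonempty, and it is closed by Lemma \ref{usc}. We show that it is open. Let $\zeta_0\in S$. Near $\zeta_0$, choose a basis of $V(\zeta)$ holomorphically and put $g_\zeta=W_{V(\zeta)}/P$. By the choice of $m$, the function $g_{\zeta_0}$ has no zero on $K$. The same then holds for $g_\zeta$ when $\zeta$ is near $\zeta_0$. Since $P$ is real,
\[
\Phi(V(\zeta))=m+\frac1\pi\int_K\Bigl|\im\frac{g_\zeta'(t)}{g_\zeta(t)}\Bigr|\,dt .
\]
For each $t$, the integrand is the absolute value of a harmonic function of $\zeta$. The integral is therefore continuous and subharmonic in $\zeta$. It has a maximum at $\zeta_0$, so it is constant near $\zeta_0$. Thus $S$ is open, and $S=\Sigma$.

Choose $t_*\in K$ with $P(t_*)\ne0$. The hyperplane $W_V(t_*)=0$ meets our projective curve. At a point of intersection $\Phi$ is maximal and $W_V$ has at least $m+1$ zeros in $K$. This contradicts the choice of $m$.
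\end{proof}

By Proposition \ref{reality}, the subspace $V_0$ is real. The integral in $\Phi(V_0)$ then vanishes, and Corollary \ref{trans} gives
\[
\max\Phi=\Phi(V_0)=Z_K(W_{V_0})\le d .
\]
This proves Theorem \ref{main} in the analytic case.

\subsection{Smooth coefficients}

Now let $E$ be any disconjugate space on $K$, with basis $y_1,\dots,y_n$, and fix $V$. By Weierstrass approximation and Hermite interpolation, there are real polynomials $y_j^{[l]}\to y_j$ in $C^n(K)$ that have the same $(n-1)$-jets as $y_j$ at each of the finitely many zeros of $W_V$ in $K$.

For large $l$ these polynomials span an $n$-dimensional disconjugate space on $K$. Otherwise we could find combinations, with coefficient vectors of norm one, that have $n$ zeros in $K$. Passing to a limit in their divided differences would give a nonzero member of $E$ with $n$ zeros. The same limiting argument shows that each of these polynomial spaces remains disconjugate on some open interval containing $K$.

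Let $W^{[l]}$ be obtained from $W_V$ by replacing each $y_j$ with $y_j^{[l]}$. By (\ref{order}), it vanishes at the zeros of $W_V$ to the same orders. Also $W^{[l]}\to W_V$ in $C^1(K)$. Fatou's lemma and the analytic case give
\[
\ind_K(W_V)\le\liminf_{l\to\infty}\ind_K(W^{[l]})\le d .
\]
This completes the proof of Theorem \ref{main}.\qed

\section{Blow-ups of the complex Toda lattice}\label{s:toda}

\subsection{Real spectrum and real time}

Suppose that the spectrum of $X(0)$ is real. Let $E$ be the space of real solutions of $\chi(\partial)y=0$, and let $V$ be the span of $y_1,\dots,y_k$, so that $\tau_k=W_V$.

If the eigenvalues $\lambda_1<\cdots<\lambda_n$ are distinct, each nonzero member of $V$ is a combination of the $e^{\lambda_jt}$ with a lowest and a highest index $j$. Let $p_1<\cdots<p_k$ be the lowest indices that occur in $V$, and let $q_1<\cdots<q_k$ be the highest. Using echelon bases of $V$, we see that (\ref{logder}) tends to $\sum\lambda_{p_i}$ as $t\to-\infty$ and to $\sum\lambda_{q_i}$ as $t\to\infty$. These indices record the fixed points that the flow connects. Put
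\[
d_k=\sum_{i=1}^k(q_i-p_i)\le k(n-k).
\]
If an eigenvalue is repeated, put $d_k=k(n-k)$.

\begin{Theorem}\label{realtime}
For every complex solution of (\ref{toda}) with real spectrum,
\begin{equation}\label{todaineq}
Z_\R(\tau_k)+\frac1\pi\int_{-\infty}^{\infty}\bigl|\im(X_{11}+\cdots+X_{kk})\bigr|\,dt\ \le\ d_k .
\end{equation}
In particular, the $\tau$-functions have at most $(n^3-n)/6$ real zeros in all.
\end{Theorem}

\begin{proof}
We prove that $\ind_\R(W_V)\le d_k$ for every $V\in Gr(k,E_\C)$. By Theorem \ref{main}, only the case of distinct eigenvalues remains. Consider the flags
\[
F_-^p=\mathrm{Span}\{e^{\lambda_jt}:j>p\},\qquad F_+^p=\mathrm{Span}\{e^{\lambda_jt}:j\le n-p\}.
\]
Since Vandermonde determinants are nonzero, $F^p(0)$ has a basis
\[
e^{\lambda_jt}+\sum_{i>n-p}c_{ji}e^{\lambda_it},\qquad j\le n-p .
\]
Translating by $T$ shows that $F^p(T)\to F_+^p$ as $T\to\infty$. In the same way $F^p(-T)\to F_-^p$. The line $F^{j-1}(-T)\cap F^{n-j}(T)$ therefore tends to the span of $e^{\lambda_jt}$. Choose $h_T\in GL(E)$ that sends each $e^{\lambda_jt}$ into this line and tends to the identity. Then $h_TF_\pm^p=F^p(\pm T)$.

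The subspace $h_TV$ has orders $p_i-1$ at $-T$ and orders $n-q_i$ at $T$. By (\ref{order}), its Wronskian has
\[
\sum_i(p_i-1)+\sum_i(n-q_i)-k(k-1)=k(n-k)-d_k
\]
zeros at these two points. Theorem \ref{main} gives $\ind_K(W_{h_TV})\le d_k$ for every compact interval $K\subset(-T,T)$. If $W_V$ has no zero on $K$, we let $T\to\infty$ and obtain $\ind_K(W_V)\le d_k$.

In general, take $K$ with no zero at its endpoints. Write $W_V=g\prod_j(t-t_j)^{m_j}$, where $t_j\in K$ and $g\ne0$ on $K$. The function $W_V(t+i\eta)$ is the Wronskian of a subspace of $E_\C$ with the same $p_i$ and $q_i$. For small $\eta>0$ it has no zero on $K$, so its index is at most $d_k$. Moreover,
\[
\im\frac{W_V'}{W_V}(t+i\eta)=-\sum_j\frac{m_j\eta}{(t-t_j)^2+\eta^2}+\im\frac{g'}{g}(t+i\eta).
\]
As $\eta\to0$, the $j$th summand concentrates at $t_j$ with mass $\pi m_j$, and the last term converges uniformly. Hence
\begin{equation}\label{shift}
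\lim_{\eta\to0^+}\ind_K\bigl(W_V(\,\cdot+i\eta)\bigr)=\ind_K(W_V).
\end{equation}
Exhausting $\R$ by such intervals finishes the proof.
\end{proof}

The bound is attained for every pair of index sets that occurs. Indeed, the subspaces whose indices satisfy $p_i'\ge p_i$ and $q_i'\le q_i$ form an intersection of two opposite Schubert varieties, of dimension $d_k$. So one of them has a Wronskian vanishing at $d_k$ prescribed nonzero real points. The inequality just proved forces $p_i'=p_i$ and $q_i'=q_i$, and it excludes a further zero at $0$. By Section \ref{ss:tau}, this Wronskian is a $\tau$-function.

For the real indefinite tridiagonal lattice, the count of Kodama and Ye is $m(n-m)$, where $m$ is the number of negative signs in the metric \cite{KY,KS}. Once multiplicities or complex solutions are included, the cubic bound is needed even for tridiagonal matrices.

\begin{Example}\label{sharp}
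Let $X_*$ be a Hessenberg matrix with real spectrum, and let $t_0\ne0$ be real. The $k$th leading minor of $e^{(t-t_0)X_*}w_0$ is the Wronskian of $F^{n-k}(t_0)$. It has a zero of order $k(n-k)$ at $t_0$ and no other real zero. So we can factor $e^{-t_0X_*}w_0=ub$, with $u$ lower unipotent and $b$ upper triangular. The matrix
\[
X(0)=u^{-1}X_*u=b\,w_0^{-1}X_*w_0\,b^{-1}
\]
is both lower and upper Hessenberg, hence tridiagonal. Since $e^{tX(0)}=u^{-1}e^{(t-t_0)X_*}w_0b^{-1}$, its $\tau$-functions are these minors up to constants. The left side of (\ref{todaineq}) equals $k(n-k)$ for all $k$ at once.

For small $\eta>0$, the complex solution $X(t+i\eta)$ has no blow-up in real time. By (\ref{shift}), the integral term alone tends to $k(n-k)$ as $\eta\to0$.
\end{Example}

\subsection{Real spectrum and complex time}

The function $\tau_k$ is an exponential polynomial with real exponents. Let $\gamma_-$ and $\gamma_+$ be the least and greatest exponents that occur in it. In any horizontal strip of finite height, $\tau_k$ has finitely many zeros, and $\tau_k'/\tau_k\to\gamma_\pm$ uniformly as $\mathrm{Re}\,t\to\pm\infty$.

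For a sum of $M$ exponentials, the classical count of zeros in such a strip has error $M-1$; see Langer \cite{La}. For $\tau_k$ with generic spectrum and initial condition, this error is $\binom nk-1$.

\begin{Theorem}\label{strip}
Let the spectrum be real, and let $N$ be the number of zeros of $\tau_k$ in the strip $a<\im t<b$ or in the strip $a\le\im t\le b$. Then
\[
\Bigl|N-\frac{(b-a)(\gamma_+-\gamma_-)}{2\pi}\Bigr|\le d_k\le k(n-k).
\]
\end{Theorem}

\begin{proof}
Suppose that no zero lies on the two boundary lines. The argument principle on long rectangles gives
\[
2\pi N=(b-a)(\gamma_+-\gamma_-)+\int_\R\im\frac{\tau_k'}{\tau_k}(x+ia)\,dx-\int_\R\im\frac{\tau_k'}{\tau_k}(x+ib)\,dx .
\]
The functions $\tau_k(x+ia)$ and $\tau_k(x+ib)$ are Wronskians of subspaces of $E_\C$ with the same $d_k$. By the proof of Theorem \ref{realtime}, each integral has absolute value at most $\pi d_k$. In general, move the two lines slightly inward for the open strip, or outward for the closed strip, and take the limit.
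\end{proof}

The error $k(n-k)$ occurs with both signs. In Example \ref{sharp} with $\lambda_j=j-1$, we have $\tau_k=c\,e^{\gamma_-t}(e^t-e^{t_0})^{k(n-k)}$. The open strip $0<\im t<2\pi$ contains no zero, and its closure contains $2k(n-k)$.

\subsection{Arbitrary complex spectrum}

Because Theorem \ref{main} allows complex subspaces, it applies along every line in the $t$-plane after the order of the equation is doubled.

\begin{Theorem}\label{disc}
Let $X(0)$ be any complex Hessenberg matrix whose spectrum lies in a closed disc of radius $\rho$. In every closed disc of radius $R$, the number of zeros of $\tau_k$ is at most
\[
k(2n-k)\Bigl(R\rho+\frac32\Bigr).
\]
\end{Theorem}

\begin{proof}
Adding a scalar to $X(0)$ multiplies $\tau_k$ by an exponential, so we may assume that $|\lambda_j|\le\rho$. Consider a segment $t=t_0+\omega s$, $0\le s\le\ell$, with $|\omega|=1$ and $\ell\rho<\pi$. Write $\omega\lambda_j=a_j+ib_j$. As functions of $s$, the $y_i$ are annihilated by the real operator
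\[
\prod_{j=1}^n\bigl((\partial_s-a_j)^2+b_j^2\bigr).
\]
The $j$th factor has the positive solution $v=e^{a_js}\cos b_j(s-\ell/2)$ on $[0,\ell]$. It therefore equals $(\partial_s-2a_j+v'/v)(\partial_s-v'/v)$. So the operator is disconjugate of order $2n$. By Theorem \ref{main}, the argument of $\tau_k$ varies by at most $\pi k(2n-k)$ along the segment.

Let $m=\lfloor2R\rho\rfloor+3$. Surround the disc by a regular $m$-gon whose inradius $R'$ is slightly larger than $R$ and whose boundary contains no zero. Since $\cot x\ge1/x-2/\pi$ for $0<x<\pi/2$, the sides have length
\[
\ell=2R'\tan(\pi/m)\le\frac{2\pi R'}{m-2}.
\]
As $m-2>2R\rho$, we have $\ell\rho<\pi$ when $R'$ is close to $R$. The argument principle now gives at most $m\,k(2n-k)/2$ zeros.
\end{proof}

For distinct eigenvalues, Voorhoeve's bound for exponential polynomials \cite{Vo} gives $2\bigl(\binom nk-1\bigr)+4kR\rho/\pi$. Theorem \ref{disc} replaces the binomial coefficient by a quadratic expression, at the cost of a larger coefficient of $R\rho$, which we do not claim to be optimal. For $k\le n/2$, Example \ref{sharp} shows that the constant term is optimal up to a factor $9/2$.

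\section{Other extensions}\label{s:other}

\subsection{Lie algebras of types $B$, $C$ and $G_2$}

Let $\mathfrak g$ be of type $B_l$, $C_l$ or $G_2$ (with $l=2$), in its representation of dimension $n=2l+1$, $2l$ or $7$. The weights have multiplicity one and form a chain in which neighbors differ by a simple root. In a suitably scaled weight basis, the sum of the simple root vectors is the matrix with 1's on the superdiagonal, and the two Borel subalgebras are triangular. The full Kostant-Toda lattice on $\mathfrak g$ is thus a restriction of (\ref{toda}).

Number the fundamental weights so that $\omega_1$ is the highest weight of this representation, and let $\tau_k^{\mathfrak g}$ be the $\tau$-function of $\omega_k$ \cite{Xie}. The sum of the first $k$ weights is $\omega_k$, except that it is $2\omega_l$ for $k=l$ in type $B_l$. So $\tau_k=\tau_k^{\mathfrak g}$, except that $\tau_l=(\tau_l^{\mathfrak g})^2$ in that case.

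\begin{Corollary}
Over all complex solutions on $\mathfrak g$ with a given real spectrum, the maximum of $\ind_\R(\tau_k^{\mathfrak g})$ is
\[
\begin{array}{ll}
B_l: & k(2l+1-k)\ \text{ for }k<l,\quad l(l+1)/2\ \text{ for }k=l,\\[0.5ex]
C_l: & k(2l-k),\\[0.5ex]
G_2: & 6\ \text{ for }k=1,\quad 10\ \text{ for }k=2 .
\end{array}
\]
\end{Corollary}

\begin{proof}
The upper bounds follow from Theorem \ref{realtime} and $\ind(f^2)=2\ind(f)$. The longest Weyl group element reverses the chain of weights, so it is represented by an antidiagonal matrix. With this matrix in place of $w_0$ and with $X_*\in\mathfrak g$, the factorization in Example \ref{sharp} takes place in the group of $\mathfrak g$ and gives equality.
\end{proof}

\subsection{KP solitons and sparse polynomials}

The soliton $\tau$-functions of the KP equation are the Wronskians in $x$ of $k$ independent combinations of $\exp(\lambda_jx+\lambda_j^2y+\lambda_j^3t)$, $j=1,\dots,n$ \cite{KS}. Let the $\lambda_j$ be real and the coefficients complex. For any fixed complex $y$ and $t$, the proofs of Theorems \ref{realtime} and \ref{strip} apply in the variable $x$. They count the poles of $u=\partial_x^2\ln\tau$ in every horizontal strip with error at most $k(n-k)$, each pole being weighted by the order of the zero of $\tau$.

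Finally, take integer exponents and put $z=e^t$. Let $f_1,\dots,f_k$ be independent complex polynomials in $z$ that together involve $n$ monomials, and let their Wronskian have $D$ nonzero roots. The Wronskians in $t$ and in $z$ differ by a power of $z$. Hence every sector of angle $\theta<2\pi$ at the origin contains $N$ of these roots, where
\[
\Bigl|N-\frac{\theta D}{2\pi}\Bigr|\le k(n-k),
\]
whatever the degrees of the monomials. The case $k=1$ is classical; see Hayman \cite{Ha}. For $k=2$ and coprime $f_1,f_2$, the critical points of $f_1/f_2$ are equidistributed in angle with error at most $2n-4$.

\end{document}
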